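\documentclass{article}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ball}{\mathcal B}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cv}[1]{\langle #1\rangle_{c}}

\begin{document}
\title{Formulas over Random Quotients of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a random quotient of a non-elementary torsion-free hyperbolic group $\Lambda$, of density $d<\frac12$ and with relators of length at most $l$. We prove that for every $\rho<1-2d$, with probability exponentially close to one, a given first order formula has the same truth value over $\Lambda$ and over $\Gamma$ at all the tuples of total length at most $\rho l$. Neither the bound $1-2d$ nor our exponent in the probability can be improved. The proof does not use quantifier elimination. It rests on a linear bound for the length of the shortest element of a definable set.
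\end{abstract}

\tableofcontents

\section{Introduction}

Tarski asked whether the non-abelian free groups of finite rank all have the same first order theory. Sela \cite{Se6} and Kharlampovich and Myasnikov \cite{KM} proved that they do, and Sela \cite{Se7} went on to analyze the theories of torsion-free hyperbolic groups. Knight conjectured that no single sentence distinguishes a random group from a free group.

In Gromov's density model \cite{Gr}, Kharlampovich and Sklinos \cite{KS1,KS2} proved this for universal and $\forall\exists$-sentences at density $d<\frac1{16}$. Massalha reached all the densities $d<\frac12$, first for universal sentences \cite{M1} and then for sentences of minimal rank \cite{M2}. Kharlampovich, Miasnikov and Sklinos \cite{KMS} removed the minimal rank assumption. The last two papers follow the quantifier elimination procedure for free groups, and their theorems give no rate of convergence. For random quotients of other torsion-free hyperbolic groups, Coulon, Fournier-Facio and Ho \cite{CFH} treated one-quantifier formulas with fixed parameters, in the few-relator model.

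We treat all formulas, all these hyperbolic groups and all the densities $d<\frac12$, and we allow parameters that grow with $l$ and depend on the relators.

Fix a non-elementary torsion-free hyperbolic group $\Lambda$ with a finite generating set. Let $\Ball_l$ be its ball of radius $l$, and fix subsets $W_l\subset\Ball_l$ with $|W_l|=|\Ball_l|^{1-o(1)}$, for example balls or spheres. A \emph{random quotient $\pi:\Lambda\to\Gamma$ of density $d$ and level $l$} is obtained by killing $|\Ball_l|^{d+o(1)}$ independent uniform elements of $W_l$. This includes Gromov's model over the free group $F_k$, and, for $d=0$, the few-relator model.

\begin{thm*}
(Main Theorem). Let $0\le d<\frac12$ and $0\le\rho<1-2d$. Let $\varphi(p_1,\dots,p_m)$ be a first order formula, possibly with constants from $\Lambda$. Let $\pi:\Lambda\to\Gamma$ be a random quotient of density $d$ and level $l$. With probability at least
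\[
1-|\Ball_l|^{-\frac{1-2d-\rho}{2}+o(1)},
\]
every tuple $p\in\Lambda^m$ with $|p_1|+\dots+|p_m|\le\rho l$ satisfies
\[
\Lambda\models\varphi(p)\iff\Gamma\models\varphi(\pi(p)).
\]
\end{thm*}

For $\Lambda=F_k$ and $m=0$, this gives the theorems on sentences of \cite{M2,KMS}, with an exponential rate. Already for $F_k$, the conclusion fails when $\rho>1-2d$, and the exponent is attained (Theorem \ref{thm:sharp}). At densities above $\frac12$ the groups of Gromov's model are finite. We do not treat the density $\frac12$, or groups with torsion.

The main tool is the following theorem, which we prove uniformly over suitable sequences of hyperbolic groups.

\begin{thm*}
For every formula $\varphi(y,p)$ there is a constant $K$ with the following property. Whenever $\Lambda\models\exists y\,\varphi(y,p)$, there is such a $y$ with $|y|\le K(1+\sum|p_i|)$.
\end{thm*}

The proofs use neither quantifier elimination nor Makanin--Razborov diagrams. In fact they also reprove that $F_k$ is an elementary subgroup of $F_{k+1}$ (Remark \ref{rem:tarski}). The results on real trees that they rely on are stated as Theorems \ref{thm:rips}, \ref{thm:imanishi} and \ref{thm:horbez}.

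The plan of the paper is the following.

In Section \ref{sec:limit} we rescale a sequence of hyperbolic groups by factors much larger than their hyperbolicity constants, as in \cite{M1,M2,CFH}. We keep the whole group $G$ that acts on the limit tree, rather than a finitely generated limit group.

Section \ref{sec:convex} introduces the convex subgroups of $G$. One of them, $G_1$, is generated by the axial and surface parts of the tree. The automorphisms of Rips and Sela \cite{RS} make any finite subset of $G_1$ arbitrarily short. We also construct generic elements, which play the role of the small cancellation words of Merzlyakov \cite{Me}.

In Section \ref{sec:approx} we approximate the remaining parts of the tree by free letters. In Section \ref{sec:ext} we deduce that the isometries between countably generated convex extensions of $G_1$ form a back-and-forth system. It follows in Section \ref{sec:short} that a witness to a formula can be moved into $G_1$, and then shortened.

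This reduces the theory of $\Gamma$ to its elements of length $O(l)$, which are studied in Section \ref{sec:relators} under a deterministic condition on the relators. The closure operation used there is modeled on those for sparse random graphs \cite{SS}, and the isoperimetric inequality adapts an argument of Ollivier \cite{Ol}.

In Section \ref{sec:final} we check the condition for random relators, and prove the Main Theorem and its optimality.

\section{Limit Actions of Sequences of Hyperbolic Groups}\label{sec:limit}

Fix a non-principal ultrafilter $\omega$. In Sections \ref{sec:limit}--\ref{sec:short}, $\Gamma_n$ is a sequence of non-elementary torsion-free hyperbolic groups, with finite generating sets whose Cayley graphs are $\delta_n$-hyperbolic, $\delta_n\ge1$. Their ultraproduct is $\Gamma^*$. We omit the index $n$, and write $\alpha=O(\beta)$ or $\alpha=o(\beta)$ if $\lim_\omega\alpha_n/\beta_n$ is finite or zero. For a sequence $\lambda$ with $\delta=O(\lambda)$, let
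\[
\Gamma^*[\lambda]=\{g\in\Gamma^*:|g|=O(\lambda)\}.
\]
A condition or a set is \emph{internal} if it is the ultraproduct of conditions or sets over the groups $\Gamma_n$. A first order formula evaluated in $\Gamma^*$ is internal. We use \emph{saturation}: countably many internal conditions, in countably many unknowns, have a common solution if every finitely many of them do.

\begin{defn}\label{def:conj}
The sequence $\Gamma_n$ has \emph{short conjugators} if for every $C$ there is $K$ with the following property. If $g,h,u\in\Gamma^*[\delta]$, and $g,h,u^{-1}gu,u^{-1}hu$ have length at most $C\delta$, then $|cu|\le K\delta$ for some $c$ that commutes with $g$ and $h$.
\end{defn}

A constant sequence, with constant $\delta$, has short conjugators because balls are finite. We assume this property until the end of Section \ref{sec:short}.

\subsection{The Limit Tree}

Fix $\mu$ with $\delta=o(\mu)$, and put
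\[
G=\Gamma^*[\mu],\qquad \|g\|=\lim_\omega|g_n|/\mu_n,\qquad A=\{g\in G:\|g\|=0\}.
\]
The ultralimit of the Cayley graphs rescaled by $1/\mu$ is a real tree $Y$. The group $G$ acts transitively on $Y$, the stabilizer of the base point $o$ is $A$, and $\|g\|=d(o,go)$. An \emph{arc} is a non-degenerate segment. We write $g(t)$ for the point of $[o,go]$ at distance $t$ from $o$.

\begin{lem}\label{lem:tree}
\begin{enumerate}
\item If $1\ne g\in G$ fixes a point of $Y$, then its fixed set is a line. We call such a line an \emph{axis}. Its stabilizer is a direct product $S_0\times\mathbb R$, where $S_0$ fixes it pointwise and $\mathbb R$ acts as the full group of translations.
\item Two axes that share an arc coincide. No element of $G$ reverses an arc.
\item If an arc $J$ lies in no axis, and $J'$ is a segment, then $gJ\subset J'$ for only finitely many $g\in G$.
\end{enumerate}
\end{lem}

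\begin{proof}
Centralizers of non-trivial elements of $\Gamma_n$ are cyclic and malnormal. For $1\ne g\in\Gamma^*$, let $\ell(g)$ be a geodesic joining its fixed points at infinity, and let $\tr(g)$ be its minimal displacement. The following standard facts hold up to a universal multiple of $\delta$. The element $g$ translates $\ell(g)$ by $\tr(g)$, and moves the midpoint of any $[z,gz]$ by $\tr(g)$. Its centralizer preserves $\ell(g)$. Its displacement on a geodesic segment is maximal at an endpoint.

Suppose that $g$ and $h$ move two points $z,z'$ by $O(\delta)$, and that $d(z,z')\ne O(\delta)$. By Definition \ref{def:conj}, there is $K$ such that every vertex $z_1\in[z,z']$ with $d(z,z_1)=O(\delta)$ is carried into the $K\delta$-ball about $z$ by an element commuting with $g$ and $h$. Take $d(z,z_1)$ to be a large multiple of $\delta$. The element is then non-trivial, so
\begin{equation}\label{eq:comm}
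g\text{ and }h\text{ commute.}
\end{equation}
If $h=g\ne1$ and $z'$ is a point of $\ell(g)$ nearest to $z$, we get a contradiction, since the centralizer almost preserves the distance to $\ell(g)$. So a point that $g$ moves by $O(\delta)$ is $O(\delta)$-close to $\ell(g)$. Hence the midpoint of any $[z,gz]$ is $O(\delta)$-close to $\ell(g)$ when $\tr(g)=O(\delta)$. For larger $\tr(g)$, the same follows from the stability of quasi-geodesics. Thus
\begin{equation}\label{eq:disp}
2d(z,\ell(g))-O(\delta)\le d(z,gz)\le2d(z,\ell(g))+\tr(g)+O(\delta).
\end{equation}

If $g\ne1$ fixes a point of $Y$, then $\tr(g)=o(\mu)$, and by \eqref{eq:disp} its fixed set is the limit of $\ell(g)$. Suppose that $g,h\neq1$ fix a common arc. Along it they act as translations by $o(\mu)$, up to $O(\delta)$. So $k=[g,h]$, $gkg^{-1}$ and $hkh^{-1}$ move a segment of length comparable to $\mu$ by $O(\delta)$, and they commute by \eqref{eq:comm}. By malnormality $g$ and $h$ commute, so they have the same axis. It follows that the stabilizer of the axis of $g$ is the centralizer of $g$ in $G$. An element that reverses an arc would have the same axis as its square, which fixes the arc. This proves (2).

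Let $c_n$ generate the centralizer of $g_n$. Since $\tr(c)=o(\mu)$, the elements $(c_n^{m_n})$ realize all the translations of the axis. This remains true if $m_n$ is required to be divisible by $j_n!$, where $j_n\to\infty$ slowly enough along $\omega$. So a $\mathbb Q$-vector space inside the abelian stabilizer maps onto $\mathbb R$, and the map splits. This proves (1).

Suppose that (3) fails. Distinct elements have distinct restrictions to $J$, so there are $k_i\in G$ that shift $J$ along itself by positive amounts $t_i\to0$. The commutator $[k_i,k_j]$ fixes $J$ outside the $2(t_i+t_j)$-neighborhood of its ends. If it is non-trivial for arbitrarily large $i$ and $j$, then $J$ lies in an axis, by (2). Otherwise the $k_i$ eventually lie in one centralizer, generated coordinatewise by some $c$. Then $\tr(c)=o(\mu)$, and \eqref{eq:disp}, applied to the $k_i$, shows that $J$ lies in the limit of $\ell(c)$. So $c$ fixes $J$. Both cases contradict the assumption.
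\end{proof}

\subsection{Pieces}

An action on a real tree is of \emph{surface type} if it is dual to an arational measured foliation on a compact surface of negative Euler characteristic. Its non-trivial point stabilizers are the boundary subgroups. An action is \emph{indecomposable} if for all arcs $I,J$, the arc $J$ is covered by a finite sequence of translates of $I$ in which consecutive terms share an arc. A \emph{free splitting} is a non-trivial action on a simplicial tree with trivial edge stabilizers.

\begin{thm}\label{thm:rips}
\begin{enumerate}
\item (\cite[Theorem 5.1, Lemma 1.18]{Gu}). Let a finitely generated torsion-free group act minimally and non-trivially on a real tree $T$, with trivial arc stabilizers. Suppose that it has no free splitting relative to some finite family of subgroups that are elliptic in $T$. Then $T$ is a graph of actions, whose vertex actions are simplicial, or on a line with dense orbits, or of surface type. An indecomposable subtree lies in one vertex tree.
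\item (\cite[Proposition 1.25]{Gu}). An action of surface type is indecomposable.
\item (\cite[Section 5]{RS}). Let the action of $S$ on $P$ be of surface type, let $X\subset S$ be finite, and let $\epsilon>0$. There are $z\in P$ and an automorphism $\alpha$ of $S$, which is a conjugation on each boundary subgroup, with $d(z,\alpha(s)z)<\epsilon$ for all $s\in X$.
\end{enumerate}
\end{thm}

\begin{defn}
A \emph{surface tree} is a subtree of $Y$ on which some subgroup of $G$ acts by an action of surface type. A \emph{piece} is an axis or a surface tree.
\end{defn}

\begin{lem}\label{lem:pieces}
Distinct pieces share no arc. The action of the full stabilizer of a surface tree on it is of surface type.
\end{lem}

\begin{proof}
By Lemma \ref{lem:tree}(2), an indecomposable subtree that shares an arc with an axis lies in that axis. So an indecomposable subtree that is not a line, and in particular a surface tree, has trivial arc stabilizers in $G$.

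Let $P,P'$ be surface trees of groups $S,S'$, sharing an arc $J$. We claim that $S$ and $S'$ do not generate their free product. Cover $J$ by translates of each of three disjoint subarcs of $J$. This gives a finite subset of $S\setminus\{1\}$ such that, for all but finitely many $z\in J$, two of its elements map a neighborhood of $z$ in $J$ into $J$. Do the same for $S'$. For $z$ outside a countable set, we get $2^m$ alternating words of each length $m$ that map a neighborhood of $z$ into $J$. Their germs come from the ball of radius $m$ in a finitely generated group of isometries of $\mathbb R$, which has polynomial growth. So two of the words agree on an arc, and are equal in $G$. This proves the claim.

Let $L$ be generated by $S$, $S'$ and finitely many elements $g$ stabilizing $P$. It acts indecomposably, and hence minimally, on the tree $T=L(P\cup P')$. Consider a free splitting of $L$ relative to the boundary subgroups of $S$ and $S'$. The groups $S$, $S'$ and $gSg^{-1}$ are elliptic in it, and by the claim they all fix the same unique vertex. So $L$ fixes this vertex, and there is no such splitting. By Theorem \ref{thm:rips}(1), the action of $L$ on $T$ is of surface type.

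By Scott's theorem \cite{Sc}, a finitely generated subgroup of infinite index in $L$ is carried by a proper subsurface of a finite cover. The leaves meet this subsurface in compact sets, so the subgroup acts simplicially on its minimal subtree. Hence $S$ and $S'$ have finite index, and $P=T=P'$. Finally $[L:S]\le|\chi(S)|$, and an $L$ that maximizes this index is the whole stabilizer of $P$.
\end{proof}

\section{Convex Subgroups}\label{sec:convex}

\begin{defn}
A subgroup $H\le G$ is \emph{convex} if $A\le H$ and $Ho$ is a subtree of $Y$. The translates of $Ho$ partition $Y$, and are called \emph{$H$-blocks}. A segment inside a block is an \emph{$H$-segment}.
\end{defn}

An element of $G$ that takes some point of $Ho$ into $Ho$ belongs to $H$. A family of arcs \emph{generates} a convex subgroup, which consists of $A$ and of those $g$ for which $[o,go]$ is a finite union of subarcs of translates of members of the family. For $X\subset G$, the segments $[o,xo]$, $x\in X$, generate the smallest convex subgroup $\cv X$ containing $X$.

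We denote by $G_1$ the convex subgroup generated by the arcs of all the pieces. Every arc of a piece is covered by finitely many translates of any other arc of it. So if $H$ is convex and $Ho$ contains an arc of a piece, then $Ho$ contains the piece, and $H$ contains its stabilizer.

\subsection{The Construction of Homomorphisms}

\begin{lem}\label{lem:cocycle}
Let $H$ be generated by a $G$-invariant family of arcs. Suppose that elements $c(v,w)\in G$ are given for points on a common member of the family, with
\[
c(u,v)c(v,w)=c(u,w),\qquad c(gv,gw)=g\,c(v,w)\,g^{-1}\quad(g\in G).
\]
Then there is a homomorphism $f:H\to G$, fixing $A$ pointwise, with $f(x^{-1}y)=x^{-1}c(xo,yo)y$ whenever the right side is defined. Conversely, every homomorphism $H\to G$ that fixes $A$ pointwise defines, by this formula, such a \emph{cocycle} $c$ on the $H$-segments.
\end{lem}

\begin{proof}
Extend $c$ to all the $H$-segments by multiplying along a subdivision. Passing to common refinements shows that this is well defined. Both identities persist; for the first, cut at the center of the tripod $u,v,w$. They imply that $f(h)=c(o,ho)h$ is a homomorphism as required. In the converse, $xf(x^{-1}y)y^{-1}$ depends only on $xo$ and $yo$ because $f$ fixes $A$, and the identities are immediate.
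\end{proof}

Often the cocycle will have the form $c(v,w)=\gamma_v^{-1}\gamma_w$ on some subtree. Then, for $xo=v$ and $yo=w$,
\begin{equation}\label{eq:frames}
f(x^{-1}y)=(\gamma_vx)^{-1}(\gamma_wy),\qquad\|f(x^{-1}y)\|=d(\gamma_vv,\gamma_ww).
\end{equation}

\begin{lem}\label{lem:shrink}
Every finite subset of $G_1$ is mapped to elements of arbitrarily small norm by automorphisms of $G_1$ that fix $A$ pointwise.
\end{lem}

\begin{proof}
Write the given elements as products of elements $x^{-1}y$, with $xo,yo$ in a common piece. We may take these pieces from a finite list of pieces that contain $o$ and lie in distinct $G$-orbits. Let $P$ be in the list, let $S$ be its stabilizer, and let $V\subset P$ be the finite set of points involved. We find $\alpha\in\operatorname{Aut}(S)$ and elements $\gamma_v\in S$, $v\in P$, such that $\gamma_{sv}=\alpha(s)\gamma_vs^{-1}$, and $v\mapsto\gamma_vv$ is a bijection of $P$ that takes $V$ to a set of small diameter.

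If $P=\mathbb R$ is an axis and $S=S_0\times\mathbb R$, take $\alpha(s_0,t)=(s_0,t/m)$ and $\gamma_v=(1,v/m-v)$, with $m$ large.

Let $P$ be a surface tree, and fix representatives of its $S$-orbits. Form a finite set $X\subset S$ as follows. For $v\in V$ with non-trivial stabilizer, include a generator of the stabilizer. For any other $v\in V$, include the element that takes the representative to $v$. Take $\alpha$ and $z$ from Theorem \ref{thm:rips}(3). For a representative $v$ with non-trivial stabilizer, choose $\gamma_v$ so that $\alpha$ is conjugation by $\gamma_v$ on the stabilizer. For any other representative, choose $\gamma_v$ with $d(\gamma_vv,z)<\epsilon$, using the density of orbits. Extend by the rule for $\gamma_{sv}$. The resulting map permutes each orbit. It takes $V$ into the $2\epsilon$-ball about $z$, because an element of $S$ with a unique fixed point in $P$ moves $z$ by twice its distance to that point.

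The cocycle $\gamma_v^{-1}\gamma_w$ is $S$-equivariant. By Lemma \ref{lem:pieces}, we can extend it equivariantly to the translates of the listed pieces, and by $1$ to the other pieces. We get an endomorphism of $G_1$, which shortens the given elements by \eqref{eq:frames}. Its inverse is obtained from $\alpha^{-1}$, by attaching $\gamma_v^{-1}$ to the point $\gamma_vv$.
\end{proof}

\subsection{Generic Tuples}

\begin{defn}
An \emph{admissible subgroup} is one of the form $\cv{G_1,X}$, with $X$ countable. An \emph{admissible map} is an isomorphism between admissible subgroups that preserves norms and fixes $G_1$ pointwise.

Elements $u_1,\dots,u_m$ of positive norm are \emph{generic over $H$} if no subarc of any $[o,u_io]$ is an $H$-segment, and $g[o,u_io]$ shares an arc with $[o,u_jo]$ only when $g=1$ and $i=j$.
\end{defn}

Let $H$ be convex. A homomorphism $H\to G$ that fixes $A$ pointwise and preserves norms is injective, and induces an equivariant isometric embedding of $Ho$. Its image is therefore convex.

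\begin{lem}\label{lem:generic}
Let $H$ be admissible. Every internal subset of $(\Gamma^*)^m$ that contains $G_1^m$ contains a tuple that is generic over $H$ and has any prescribed positive norms.
\end{lem}

\begin{proof}
Let $H=\cv{G_1,x_1,x_2,\dots}$. In a tree, $[v,w]\cap[v',w']$ has length
\[
\tfrac12\,|d(v,v')+d(w,w')-d(v,w')-d(w,v')|.
\]
Use this expression to measure overlaps in the rescaled Cayley graphs. For each $q$ we impose an internal condition: the rescaled lengths of the $u_i$ are correct up to $1/q$, and every translate $g[1,u_i]$ has overlap at most $1/q$ with $[1,x_1],\dots,[1,x_q]$, and also with $[1,u_j]$ unless $g=1$ and $i=j$. These conditions together imply genericity, since an arc of a piece shares an arc with a translate of itself by a non-trivial element. By saturation, it suffices to satisfy each of them in $G_1^m$. We can check this in $Y$, as elements $g\notin G$ give negligible overlaps.

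Two non-commuting elements of $A$ give two distinct axes through $o$, so two distinct axes pass through every point. Choose $u_i\in G_1$ of the prescribed norms, so that $[o,u_io]$ consists of very short steps along axes, with consecutive steps on distinct axes. Let all the steps have distinct lengths, different from the countably many lengths of the intersections of axes with the segments $[o,x_jo]$. An overlap of length $1/(2q)$ contains two consecutive steps in its interior. Each of them is matched with the full intersection of an axis with the other segment. By the choice of lengths, each is matched with itself. So $i=j$, and $g$ fixes arcs of two distinct axes. Hence $g=1$.
\end{proof}

\begin{lem}\label{lem:subst}
Let $f:H\to H'$ be admissible, let $u$ be generic over $H$, and let $\|t_i\|=\|u_i\|$. Then $f$ extends to a homomorphism $\cv{H,u}\to\cv{H',t}$ that takes $u_i$ to $t_i$ and does not increase norms. If $t$ is generic over $H'$, the extension is admissible.
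\end{lem}

\begin{proof}
For $v=u_i(r)$ choose $\gamma_v$ with $\gamma_vv=t_i(r)$, taking $1$ and $t_iu_i^{-1}$ at the two endpoints. By genericity, the resulting cocycles on the arcs $[o,u_io]$ extend equivariantly, and do not conflict with each other or with the cocycle of $f$. Apply Lemma \ref{lem:cocycle} and \eqref{eq:frames}. If $t$ is generic, then $f^{-1}$ and the elements $\gamma_v^{-1}$ give an inverse, which does not increase norms either.
\end{proof}

\section{Approximations by Free Letters}\label{sec:approx}

We use two further results on real trees. The first is Imanishi's theorem, applied after cutting a finite tree into intervals.

\begin{thm}\label{thm:imanishi}
(\cite[Theorem 3.1]{GLP}). Consider finitely many isometries between arcs of a finite tree, and a finite set of points that includes its vertices. The tree can be subdivided into finitely many arcs, with none of these points in their interiors. The arcs can be grouped into families, which the isometries preserve up to finitely many points, and each of which is of one of two kinds:
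\begin{enumerate}
\item \emph{Simplicial}: an isometry that is defined on a subarc of an arc of the family maps that whole arc onto an arc of the family.
\item \emph{Minimal}: under the restrictions of the isometries to open intervals, the orbit of every interior point of an arc of the family is dense in the family.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:horbez}
(\cite[Section 5]{Ho}). Let $L=L_1*\dots*L_q*F$ be finitely generated, with $F$ free. Let $L$ act minimally and non-trivially on a real tree $T$, with trivial arc stabilizers and with every $L_i$ elliptic. Then there is a sequence of minimal simplicial metric $L$-trees, with trivial edge stabilizers and with every $L_i$ elliptic, that admit equivariant $1$-Lipschitz maps to $T$, and whose translation lengths converge to those of $T$.
\end{thm}

Let $H$ be convex, and let $\tau=(\tau_1,\dots,\tau_m)$ be free letters with assigned \emph{values} $t_i\in G$. An element of $H*F(\tau)$ then has a value in $G$. Its \emph{weight} is the sum of the norms of the values of the letters and of the $H$-syllables in its reduced form.

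For $v\in Y$ fix $x_v\in G$ with $x_vo=v$, where $x_o=1$. Put $\langle v,w\rangle=x_v^{-1}x_w$ and $a(g,v)=x_{gv}^{-1}gx_v\in A$. We will construct elements $\Theta(v,w)\in H*F(\tau)$, of value $\langle v,w\rangle$, which satisfy $\Theta(u,v)\Theta(v,w)=\Theta(u,w)$ and certain instances of
\begin{equation}\label{eq:equiv}
\Theta(gv,gw)=a(g,v)\,\Theta(v,w)\,a(g,w)^{-1}.
\end{equation}
Then $\hat g=\Theta(o,go)a(g,o)$ has value $g$. Since $a(gh,o)=a(g,ho)a(h,o)$, we have $\widehat{gh}=\hat g\hat h$ whenever \eqref{eq:equiv} holds for $v=o$ and $w=ho$.

\begin{lem}\label{lem:thin}
Let $L\le G$ and $1\ne A_0\le L\cap A$ be finitely generated. Suppose that the convex hull $T$ of $Lo$ contains no arc of a piece. Let $X\subset L$ be finite, and let $\epsilon>0$. There is a homomorphism $g\mapsto\hat g$ from $L$ to some $A*F(\tau)$, fixing $A_0$ pointwise, such that $\hat g$ has value $g$, and has weight at most $\|g\|+\epsilon$ for $g\in X$.
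\end{lem}

\begin{proof}
We may assume $T\ne\{o\}$. Arc stabilizers in $T$ are trivial. Fix $1\ne b\in A_0$. The midpoint of $[v,bv]$ is $o$ for every $v\in T$, so the action on $T$ is minimal and non-trivial.

Let $L=L_1*\dots*L_q*F$ be the Grushko decomposition relative to $A_0$, with $A_0\le L_1$. Suppose that some $L_i$ is not elliptic, and apply Theorem \ref{thm:rips}(1) to its minimal subtree. No vertex action is of surface type. None is on a line with dense orbits, since by Lemma \ref{lem:tree}(3) such a line is an axis. So the subtree is simplicial, which contradicts the relative free indecomposability of $L_i$.

Thus Theorem \ref{thm:horbez} gives simplicial trees $j:T'\to T$. Let $o'$ be the vertex fixed by $A_0$, so that $j(o')=o$. The translation length of $b\cdot gbg^{-1}$ is $2\|g\|$ in $T$ and $2d(o',go')$ in $T'$. We can therefore choose $T'$ with $d(o',go')\le\|g\|+\epsilon$ for $g\in X$.

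For one edge $(v,w)$ in each orbit of edges of $T'$, let $\Theta(v,w)$ be a new letter of value $\langle jv,jw\rangle$. Extend $\Theta$ to all the edges by \eqref{eq:equiv}, with $a(g,jv)$ in place of $a(g,v)$. This is possible because $L$ acts freely on the edges. Then extend it multiplicatively along paths. The homomorphism $\hat g=\Theta(o',go')a(g,o)$ is as required, since the weight of $\hat g$ is at most $d(o',go')$.
\end{proof}

\begin{thm}\label{thm:approx}
Let $H\supset G_1$ be convex, let $X\subset G$ be finite, and let $\epsilon>0$. There are elements $\hat s$, $s\in X$, of some $H*F(\tau)$, such that:
\begin{enumerate}
\item $\hat s$ has value $s$, and weight at most $\|s\|+\epsilon$.
\item $\widehat{ss'}=\hat s\hat s'$ whenever $s,s',ss'\in X$.
\item $\hat s=s$ for $s\in X\cap H$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:imanishi} to the convex hull of $\{o\}\cup Xo$, with these points marked, and to the isometries $s:[o,s'o]\to[so,ss'o]$ for $s,s',ss'\in X$. Call a family an \emph{$H$-family} if all its arcs are $H$-segments.

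A minimal family that contains a non-degenerate $H$-segment is an $H$-family. Indeed, by density, every interior point of its arcs has a neighborhood that is an $H$-segment. The germ of an arc at an endpoint has an infinite orbit, for otherwise the nearby points would have finite orbits. So this germ is a translate of a germ at an interior point. The assertion follows by compactness. In particular, the other minimal families contain no arc of a piece.

Cut the domain of each isometry at the endpoints of the arcs, and at the preimages of these endpoints. Each part, and its image, lies in a single arc, and the two arcs belong to the same family. Let $V$ be the finite set consisting of $o$, the endpoints of the arcs, the cut points and their images. It meets the arcs of simplicial families only at their endpoints. We define $\Theta(v,w)$ for $v,w\in V$ on a common arc.

In an $H$-family, put $\Theta(v,w)=\langle v,w\rangle\in H$.

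In any other simplicial family, choose one arc $[v,w]$, and let $\Theta(v,w)$ be a new letter of value $\langle v,w\rangle$. This arc lies in no axis, so by Lemma \ref{lem:tree} every arc of the family is $g[v,w]$ for a unique $g\in G$. Define $\Theta$ on it by \eqref{eq:equiv}.

Treat the remaining minimal families together. Let $A_0$ be generated by the $a(s,v)$, for $s\in X$ and $v\in V$, and by a non-trivial element of $A$. Let $L$ be generated by $A_0$ and the $\langle v,w\rangle$, for $v,w\in V$ on a common arc of these families. Every segment in the convex hull of $Lo$ is covered by finitely many translates of these arcs, so Lemma \ref{lem:thin} applies. Let $\Theta(v,w)$ be the image of $\langle v,w\rangle$ under the resulting homomorphism, written in new letters.

Extend $\Theta$ to $V\times V$ by multiplying along segments. In all three cases \eqref{eq:equiv} holds for each isometry on each part of its domain, and hence on the whole domain. So $\hat s=\Theta(o,so)a(s,o)$ satisfies (2). It satisfies (1) if the error in Lemma \ref{lem:thin} is small enough. If $s\in H$, then all the arcs in $[o,so]$ belong to $H$-families, which gives (3).
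\end{proof}

\section{Extensions of Admissible Maps}\label{sec:ext}

\begin{thm}\label{thm:extension}
Let $f:H\to H'$ be admissible, and let $y\in G$. Let $D\subset\Gamma^*$ be an internal set that contains the subgroup $\langle H',u\rangle$ for every tuple $u$ generic over $H'$. Then $f$ extends to an admissible map $f_1$, defined at $y$, with $f_1(y)\in D$.
\end{thm}

\begin{proof}
We collect all the overlaps involving $y$ in a countable subgroup, embed this subgroup without creating new overlaps, and then pass to the convex subgroup that it generates.

\emph{Step 1: the countable subgroup.} There is a countable subgroup $B\le G$, with $y\in B$ and $H\subset\cv{G_1,B}$, such that the convex hull $Z$ of $Bo$ has the following properties.
\begin{enumerate}
\item[(a)] If $g\in G$ maps into $Z$ an arc of $Z$ that lies in no axis, then $g\in B$.
\item[(b)] If an $H$-block $Q$ meets $Z$, then $Q\cap Z$ is either the convex hull of $Q\cap Bo$, or a single point with trivial stabilizer in $B$.
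\end{enumerate}
To see this, note that every segment of $Z$ lies in a $B$-translate of some $[o,bo]$. Also, if a subarc of $[o,bo]$ lies in no axis, then its interior contains an arc $[b(t),b(t')]$, with $t,t'$ rational, that lies in no axis. Now enlarge $B$ countably many times by the following operations. For each such rational arc and each $b'\in B$, add the finitely many elements that map the arc into $[o,b'o]$. For each of the countably many blocks that share an arc with $[o,bo]$, add to $Bo$ a countable set whose convex hull is the intersection. For each elliptic $b\ne1$, add to $Bo$ a point of its axis. Since an axis lies in one block, the union satisfies (a) and (b).

\emph{Step 2: the conditions.} We look for elements $z_b\in\Gamma^*$, $b\in B$, that satisfy the following.
\begin{enumerate}
\item[(i)] $z_bz_{b'}=z_{bb'}$, $\|z_b\|=\|b\|$, $z_y\in D$, and $z_b=f(b)$ for $b\in B\cap H$.
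\item[(ii)] Let $b,b'\in B$, and let $\eta,t,t'$ be rational, with $0<2\eta<t<t'<\|b\|-2\eta$. Suppose that $J=[b(t),b(t')]$ lies in no axis. Let $E\subset B$ be the finite set of elements that map $J$ into $[o,b'o]$. Then every $g$ that moves $z_b(t-2\eta)$ and $z_b(t'+2\eta)$ to within $\eta/2$ of $[o,z_{b'}o]$ equals $z_e$ for some $e\in E$.
\end{enumerate}
We read (ii) on geodesics of the rescaled Cayley graphs, and express each equality of norms by countably many approximate equalities. All the conditions are then internal. To verify (ii), it suffices to do so in $Y$, with $\eta$ in place of $\eta/2$.

\emph{Step 3: finitely many conditions can be satisfied.} Let $X\subset B$ be a finite set containing the elements that they involve. For each instance of (ii) and each $e\in E$, let $X$ also contain $1,b,b',e,eb$ and all their quotients $x^{-1}x'$. Apply Theorem \ref{thm:approx} with a small $\epsilon$. Letters whose values lie in $A$ can be replaced by those values. Let $t_i$ be the values of the other letters, and let $u$ be generic over $H'$ with $\|u_i\|=\|t_i\|$. For $s\in X$, let $z_s$ be the image of $\hat s$ under $f$ and $\tau_i\mapsto u_i$.

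Put $H^+=\cv{H',u}$. By Lemma \ref{lem:subst}, $f^{-1}$ extends to a homomorphism $\zeta:H^+\to G$ that takes $u_i$ to $t_i$ and does not increase norms. Then $\zeta(z_s)=s$, and
\[
\|s\|\le\|z_s\|\le\|s\|+\epsilon.
\]
So the given conditions from (i) hold for small $\epsilon$. The map $\zeta$ induces an equivariant $1$-Lipschitz map $H^+o\to Y$, which takes $z_s(r)$ to within $O(\epsilon)$ of $s(r)$. The implied constants in this step are absolute.

Let $g$ be as in (ii), with $\eta$ in place of $\eta/2$. It maps $[z_b(t-\eta),z_b(t'+\eta)]$ into $[o,z_{b'}o]$, so $g\in H^+$. The element $e=\zeta(g)$ moves $b(t-\eta)$ and $b(t'+\eta)$ to within $O(\epsilon)$ of $[o,b'o]$. For small $\epsilon$ this gives $e\in E$. We show that $k=z_e^{-1}g\in\ker\zeta$ is trivial.

For $t\le r\le t'$, write $e\,b(r)=b'(r')$. The point $g\,z_b(r)$ lies on $[o,z_{b'}o]$, and applying $\zeta$ shows that it is within $O(\epsilon)$ of $z_{b'}(r')$. So is the point $z_e\,z_b(r)$, because the mutual distances of $z_eo,z_{eb}o,o,z_{b'}o$ are within $\epsilon$ of those of $eo,ebo,o,b'o$. Hence $k$ shifts the middle half of $[z_b(t),z_b(t')]$ along this arc by $O(\epsilon)$. If the shift were non-zero, $\zeta$ would be periodic on the middle half, and would map it to a set of diameter $O(\epsilon)$. This is false for small $\epsilon$. So $k$ fixes a point of $H^+o$, and is conjugate in $H^+$ to an element of $A$. Since $\zeta$ is injective on $A$, we get $k=1$.

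By saturation, all the conditions have a common solution. The homomorphism $\tilde f(b)=z_b$ induces an equivariant isometric embedding $\tilde f:Z\to Y$, and (ii) gives:
\begin{enumerate}
\item[(c)] If an arc $J\subset Z$ lies in no axis, and $g\tilde f(J)\subset\tilde f(Z)$, then $g\in\tilde f(B)$.
\end{enumerate}

\emph{Step 4: the homomorphism $f_1$.} We choose elements $\gamma_v$, $v\in Z$, with
\[
\gamma_vv=\tilde f(v),\qquad\gamma_{bv}=\tilde f(b)\gamma_vb^{-1}\quad(b\in B).
\]
If $v=bho$ with $b\in B$ and $h\in H$, put $\gamma_v=\tilde f(b)f(h)(bh)^{-1}$. This is well defined, since $\tilde f=f$ on $B\cap H$ and $f$ fixes $A$. The isometric embedding $bho\mapsto\tilde f(b)f(h)o$ of the block agrees with $\tilde f$ at the points of $Bo$. By (b), it agrees with $\tilde f$ at all the points of $Z$ in the block. On the remaining points of $Z$ the group $B$ acts freely, and we choose $\gamma_v$ on representatives of the orbits.

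On the $H$-segments of $Z$, the cocycle $\gamma_v^{-1}\gamma_w$ equals the cocycle of $f$. If $g$ maps an arc of $Z$ into $Z$, then by (a) either $g\in B$ or the arc is an $H$-segment. In both cases the cocycle is equivariant under $g$ on this arc. So the two cocycles extend to a single one, on the $H$-segments and the translates of the arcs of $Z$. Lemma \ref{lem:cocycle} gives a homomorphism $f_1:\cv{G_1,B}\to G$ that extends $f$ and $\tilde f$.

\emph{Step 5: $f_1$ preserves norms.} Call $h$ a \emph{$Z$-letter} if $[o,ho]$ is an arc in a translate of $Z$, and a \emph{$P$-letter} if it is an arc of a piece. The map $f_1$ fixes the $P$-letters, and preserves the norms of the $Z$-letters by \eqref{eq:frames}. Every element of $\cv{G_1,B}\setminus A$ is a product of letters without cancellation, and initial parts of letters are letters. To exclude cancellation in the image, it therefore suffices to show, for letters $h$ and $h'$, that
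\[
f_1(h)o=f_1(h')o\quad\Longrightarrow\quad ho=h'o.
\]
This is clear for two $P$-letters.

Let $h,h'$ be $Z$-letters, with $x[o,ho]=[v,w]\subset Z$ and $x'[o,h'o]=[v',w']\subset Z$. By the previous case and symmetry, we may assume that $[v,w]$ lies in no axis. By \eqref{eq:frames}, $g=(\gamma_{v'}x')(\gamma_vx)^{-1}$ takes $\tilde f(v),\tilde f(w)$ to $\tilde f(v'),\tilde f(w')$. By (c), $g=\tilde f(e)$ with $e\in B$, and so $ev=v'$ and $ew=w'$. Then $x'x^{-1}=\gamma_{v'}^{-1}\tilde f(e)\gamma_v=e$, which gives $h'o=ho$.

So $f_1$ is a norm preserving isomorphism from $\cv B$ onto a convex subgroup. Finally, let $h$ be a $Z$-letter and let $h'$ be a $P$-letter. The tree of $f_1(\cv B)$ contains the arc $[o,h'o]$ of a piece. So it contains the whole piece, and $f_1(\cv B)$ contains the stabilizer of the piece. Pulling this action back, we see that $[o,ho]$ lies in a piece. We are in the first case again.

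Hence $f_1$ is an admissible map onto $\cv{G_1,\tilde f(B)}$, and $f_1(y)=z_y\in D$.
\end{proof}

\begin{cor}\label{cor:elem}
An admissible map preserves the truth value in $G$ of every formula.
\end{cor}

\begin{proof}
Inverses of admissible maps are admissible. By Theorem \ref{thm:extension} with $D=\Gamma^*$, the admissible maps form a back-and-forth system.
\end{proof}

\section{Short Witnesses}\label{sec:short}

\begin{lem}\label{lem:tv}
Suppose that $\psi(y,x)$ has the same truth value in $G$ and in $\Gamma^*$ at all the tuples from $G$. Let $H\supset G_1$ be convex, and let $b$ be a tuple from $H$. If $G\models\exists y\,\psi(y,b)$, then $G\models\psi(y,b)$ for some $y\in H$.
\end{lem}

\begin{proof}
We may replace $H$ by the admissible subgroup $\cv{G_1,b}$. The set $D=\{y:\Gamma^*\models\neg\psi(y,b)\}$ is internal. By Corollary \ref{cor:elem}, admissible maps that fix $b$ preserve $D$ and its complement. Assuming that $H\subset D$, we show that $G\subset D$.

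Let $u$ be an $m$-tuple generic over $H$, and let $w$ be a word with coefficients in $H$. The internal set $\{t:w(t)\in D\}$ contains $G_1^m$. By Lemma \ref{lem:generic}, it contains a generic tuple $u'$ with the same norms as $u$. By Lemma \ref{lem:subst}, some admissible map fixes $H$ pointwise and takes $u$ to $u'$. So $w(u)\in D$.

Thus Theorem \ref{thm:extension} applies to $D$ and the identity of $H$. Every $y\in G$ is mapped into $D$ by an admissible map that fixes $b$, and so $y\in D$.
\end{proof}

\begin{thm}\label{thm:short}
Let the sequence $\Gamma_n$ have short conjugators.
\begin{enumerate}
\item If $\delta=O(\lambda)$, then $\Gamma^*[\lambda]$ is an elementary subgroup of $\Gamma^*$.
\item If $\delta=o(\mu)$, then every convex subgroup of $G=\Gamma^*[\mu]$ that contains $G_1$ is an elementary subgroup of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Call a formula \emph{absolute} if, for every $\lambda$ as in (1), it has the same truth values in $\Gamma^*[\lambda]$ and in $\Gamma^*$. Atomic formulas are absolute, and so are Boolean combinations of absolute formulas. Suppose that $\varphi(y,p)$ and all its subformulas are absolute. We prove that $\exists y\,\varphi$ is absolute.

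Let $p$ be a tuple from $\Gamma^*[\lambda]$, with $\Gamma^*\models\exists y\,\varphi(y,p)$. Choose $y_n$ of minimal length with $\Gamma_n\models\varphi(y_n,p_n)$, and put $\mu_n=|y_n|$. It suffices to show that $\mu=O(\lambda)$. Otherwise $\lambda=o(\mu)$, so the previous sections apply to $G=\Gamma^*[\mu]$, and the entries of $p$ lie in $A$.

By Lemma \ref{lem:tv} and induction on subformulas, $\varphi$ has the same truth values in $G_1$ and in $G$. By the same lemma, $\varphi(y',p)$ holds for some $y'\in G_1$. By Lemma \ref{lem:shrink}, an automorphism of $G_1$ fixes $p$ and takes $y'$ to an element $y''$ with $\|y''\|<1$. Then $\varphi(y'',p)$ holds in $G_1$, hence in $G$, and hence in $\Gamma^*$. This contradicts the choice of $y_n$.

So all formulas are absolute, which is (1). Now (2) follows from Lemma \ref{lem:tv} and the Tarski--Vaught test.
\end{proof}

\begin{cor}\label{cor:linear}
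For every formula $\varphi(y,p)$ there is $K$ such that, whenever $\Lambda\models\exists y\,\varphi(y,p)$, there is such a $y$ with $|y|\le K(1+\sum|p_i|)$.
\end{cor}

\begin{proof}
Otherwise take a counterexample for each $K=n$, and apply Theorem \ref{thm:short}(1) to the constant sequence $\Lambda$, with $\lambda=1+\sum|p_i|$.
\end{proof}

\section{Quotients by Incompressible Relators}\label{sec:relators}

\begin{defn}
A set $R\subset\Ball_l$ is \emph{$(\theta,M)$-incompressible} if for no $1\le m\le M$ can $m$ distinct elements of $R$ be written as words of length at most $M$ in elements $y_1,\dots,y_M\in\Lambda$ with $\sum|y_j|\le\theta ml$.
\end{defn}

In this section we fix $\theta>\frac12$, and put $\kappa=2\theta-1$. We fix integers $l_n\to\infty$ and $(\theta,n)$-incompressible sets $R_n\subset\Ball_{l_n}$. The notation $G,A,Y,G_1$ now refers to the constant sequence $\Lambda$ and to $\mu=l$, so that $G=\Lambda^*[l]$. Let $R\subset G$ be the ultraproduct of the $R_n$. Its elements, the \emph{relators}, have norm at most $1$. Let $N$ be the normal closure of $R$ in $G$.

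\subsection{New and Free Positions}

Let $x=(x_1,\dots,x_q)$ be a tuple from $G$, and put $\|x\|=\sum\|x_i\|$. A \emph{position} of $x$ is a pair $(i,t)$ with $0<t<\|x_i\|$, which we think of as the point $x_i(t)$ of $[o,x_io]$. Positions are ordered lexicographically, and carry the Lebesgue measure. Two positions are \emph{equivalent} if an element of $G$ takes one to the other, and maps a neighborhood in the first segment onto a neighborhood in the second. A position is \emph{new} if it is equivalent to no earlier position, and \emph{free} if it is equivalent to no other position. Both conditions are closed. Let $\nu(x)$ be the measure of the set of new positions.

If a neighborhood of a position lies in an axis, then the position is not new. On the other positions, the equivalence is given by countably many partial isometries, by Lemma \ref{lem:tree}(3).

\begin{lem}\label{lem:free}
Let $x$ be a tuple, possibly empty, and let $r$ be a tuple of $m$ distinct relators. Then $\nu(x,r)\ge\theta m$. The positions of $r$ that are free in $(x,r)$ have measure at least $\kappa m-\|x\|$.
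\end{lem}

\begin{proof}
Up to measure $\epsilon$, the positions of $(x,r)$ that are not new are covered by finitely many arcs, each of which is a translate of an arc of positions wholly preceding it. The uncovered positions form finitely many intervals, of total length at most $\nu(x,r)+\epsilon$. By induction from left to right, the convex subgroup generated by their closures contains $x$ and $r$. So each entry of $r$ is a product of elements of $A$ and of elements $\langle v,w\rangle$, with $v,w$ on one of these closed intervals. Subdivide the intervals at the finitely many points that occur. We see that $r$ lies in a subgroup generated by finitely many elements of total norm at most $\nu(x,r)+\epsilon$. Incompressibility gives $\nu(x,r)\ge\theta m$.

Let $U$ be the set of positions of $r$ that are equivalent to no position of $x$. Let $U_1\supset U_0$ be its subsets of new and of free positions. Send each point of $U_1\setminus U_0$ to another equivalent position, using the first available partial isometry from a countable list. Distinct new positions are inequivalent, so this is a measure preserving injection into $U\setminus U_1$. Thus $2|U_1|\le|U|+|U_0|$. Also $\nu(x,r)\le\|x\|+|U_1|$ and $\nu(r)\le m-|U|+|U_1|$. Adding these, we get $2\theta m\le\|x\|+m+|U_0|$.
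\end{proof}

Say that $x$ \emph{covers} a finite set $R'\subset R$ if almost no position of $R'$ is free in $(x,R')$. By Lemma \ref{lem:free}, this implies $|R'|\le\|x\|/\kappa$. The union of two covered sets is covered, so there is a largest one, $R(x)$. It increases with $x$, it contains every relator that is an entry of $x$, and it is empty if $\|x\|<\kappa$. Put
\[
H(x)=\cv{G_1,x,R(x)}.
\]

\subsection{The Construction of Retractions}

\begin{lem}\label{lem:retract}
Let $x$ be a subtuple of $x'$. There is a retraction $\sigma$ of $H(x')$ onto a convex subgroup containing $G_1$, such that:
\begin{enumerate}
\item $\sigma$ kills $R(x')$.
\item For $y\in\{x,x'\}$ and $h\in H(y)$, the element $\sigma(h)h^{-1}$ lies in the normal closure of $R(y)$ in $H(y)$.
\item If $x=x'$, then $\|\sigma(x)\|\le(1+1/\kappa)^{\|x\|/\kappa}\|x\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Enumerate $R(x')$ as $r_1,\dots,r_{m'}$, with $R(x)=\{r_1,\dots,r_m\}$, choosing the relators from last to first as follows. For $i>m$, the set $U_i$ of positions of $r_i$ that are free in $(x,r_1,\dots,r_i)$ has positive measure. This is possible by the maximality of $R(x)$. For $i\le m$, the set $U_i$ of positions of $r_i$ that are free in $(r_1,\dots,r_i)$ has measure at least $\kappa$. This is possible by Lemma \ref{lem:free}.

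For $z\in U_i$, let $e_z$ be the germ of $[z,r_io]$ at $z$. A \emph{crossing} of $e_z$ by a segment is an element $g\in G$ for which $ge_z$ is the germ of a subarc of the segment, in either direction. Crossings by $h\in G$ are crossings by $[o,ho]$.

Only countably many pieces share an arc with $[o,r_io]$. Each contains only countably many free positions, since its arcs are covered by translates of each other. So $e_z$ lies in no piece for almost every $z\in U_i$. For a given $h$, only countably many elements $g$ are crossings of such germs, by Lemma \ref{lem:tree}(3). Discard the endpoints of the corresponding segments $[o,r_io]\cap g^{-1}[o,ho]$. For the remaining $z$, every crossing maps a whole neighborhood of $z$ into $[o,ho]$. Since these positions are free, the map $(z,g)\mapsto gz$ is injective, and
\begin{equation}\label{eq:cross}
\int_{U_i}\#\{\text{crossings of }e_z\text{ by }h\}\,dz\le\|h\|.
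\end{equation}
Therefore, for almost every $z\in U_i$, the germ $e_z$ is crossed finitely often by each element of $H(x')$, exactly once by $r_i$, and never by $G_1$ or by $r_1,\dots,r_{i-1}$. If $i>m$, it is never crossed by $H(x)$.

Put $H_{m'}=H(x')$. For $i=m',\dots,1$, choose such a $z\in U_i$, and let $H_{i-1}$ be the convex subgroup of the elements of $H_i$ that do not cross $e_z$. Note that $r_i\in H_i$. Let an $H_i$-segment $[v,w]$ have crossings $g_1,\dots,g_q$, in this order from $v$ to $w$. Put
\[
c(v,w)=\prod_{j=1}^q g_jr_i^{-\epsilon_j}g_j^{-1},
\]
where $\epsilon_j=1$ if $g_je_z$ points toward $w$, and $\epsilon_j=-1$ otherwise. This is a cocycle. The homomorphism $\sigma_i:H_i\to G$ that it defines fixes $H_{i-1}$ pointwise, and kills $r_i$.

Every $h\in H_i$ is a product, without cancellation, of elements of $H_{i-1}$ and of one element $(u^{-1}u')^{\pm1}$ for each crossing. Here $uo=z$, and $u'o$ is slightly further along $[o,r_io]$. We have $\sigma_i(u^{-1}u')=u^{-1}\cdot r_i^{-1}u'$. Neither factor crosses $e_z$, and their norms add up to at most $1$. So $\sigma_i$ retracts $H_i$ onto $H_{i-1}$, and increases the norm by at most the number of crossings.

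Let $\sigma=\sigma_1\circ\dots\circ\sigma_{m'}$. Then (1) is clear. If $h$ and $r_i$ lie in $H(y)$, then so do the crossings $g_j$, because $H(y)$ is convex. Since $\sigma_i$ fixes $H(x)$ for $i>m$, this gives (2). If $x=x'$, then by \eqref{eq:cross} we can choose each $z$ so that the number of crossings by the current image of $x$ is at most $1/\kappa$ times its norm. This gives (3).
\end{proof}

\begin{thm}\label{thm:lift}
For every tuple $x$ from $G$ there is a tuple $\tilde x\equiv x\pmod N$ that satisfies the same formulas in $G$ as $xN$ does in $G/N$, and such that $\|\tilde x\|\le(1+1/\kappa)^{\|x\|/\kappa}\|x\|$. If $\|x\|<\kappa$, we can take $\tilde x=x$.
\end{thm}

\begin{proof}
First, $N\cap H(x)$ is the normal closure of $R(x)$ in $H(x)$, for every $x$. Indeed, write $h\in N\cap H(x)$ as a product of conjugates of relators, and add these relators and the conjugators to $x$ to form $x'$. Then $\sigma(h)=1$, and Lemma \ref{lem:retract}(2) applies.

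It follows that for any $x\subset x'$ the kernel of $\sigma$ is $N\cap H(x')$. So $\sigma$ identifies the inclusion $H(x)N/N\le H(x')N/N$ with the inclusion
\[
H(x)\cap\sigma(H(x'))\le\sigma(H(x')).
\]
These two groups are convex and contain $G_1$. By Theorem \ref{thm:short}(2) both are elementary in $G$, so the inclusion is elementary. Thus $G/N$ is the union of an elementary directed system of the groups $H(x)N/N$, and is an elementary extension of each of them. Now take $x'=x$ and $\tilde x=\sigma(x)$. If $\|x\|<\kappa$, then $R(x)$ is empty and $\sigma$ is the identity.
\end{proof}

\subsection{General Properties of the Quotients}

For $w\in N$, let $f(w)$ be the least number of conjugates of relators and their inverses whose product is $w$.

\begin{lem}\label{lem:area}
Let $1\ne w\in N$. Then $f(w)\le\|w\|/\kappa$. Moreover, there are $r\in R$ and $g\in G$ such that $g[o,ro]$ meets $[o,wo]$, and $f(gr^{\pm1}g^{-1}w)<f(w)$ for one of the signs.
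\end{lem}

\begin{proof}
Take a disc with $f=f(w)$ holes, triangulated with one vertex on each boundary circle and no other vertices. A shortest expression for $w$ gives a labeling of the oriented edges by elements of $G$, with trivial product around each triangle. The outer circle is labeled by $w$, and the suitably oriented inner circles are labeled by relators.

Identify an edge labeled $g$ with $[o,go]$. The boundary of each triangle then maps onto a tripod. Join the points with the same image by disjoint arcs in the triangle. Passing through a triangle is invertible and preserves measure. So, by Poincar\'e recurrence, almost every leaf that starts on the boundary ends at another boundary point. The two ends are equivalent positions. The equivalence is realized by the label $g$ of the path that joins the vertices of their circles by way of the leaf.

List the distinct relators as $r_1,\dots,r_m$, with multiplicities $n_1\ge\dots\ge n_m>n_{m+1}=0$. Call a point of an inner circle new if its position is new in $(r_1,\dots,r_m)$. By Lemma \ref{lem:free}, the new points have measure
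\[
\sum_j(n_j-n_{j+1})\,\nu(r_1,\dots,r_j)\ge\theta f.
\]
Suppose that a leaf as above joins two new points. They are the same position of the same relator, on two different circles. Then $g$ fixes an arc that lies in no axis, so $g=1$. The two circles are oppositely oriented, because the surface is orientable. So the curve that surrounds the two circles and the leaf has trivial label. This contradicts the minimality of $f$.

Let $\beta$ be the measure of the leaves that join an inner circle to the outer one. We get $\theta f\le\beta+(f-\beta)/2$, and hence $\kappa f\le\beta\le\|w\|$. In particular there is such a leaf, and cutting along it proves the second statement.
\end{proof}

\begin{thm}\label{thm:quotients}
Let $\Gamma_n=\Lambda/\langle\!\langle R_n\rangle\!\rangle$, with the generating set of $\Lambda$. For $\omega$-almost every $n$, the group $\Gamma_n$ is non-elementary, torsion-free and $\delta_n$-hyperbolic, where $\delta_n$ is a constant multiple of $l_n$. The sequence has short conjugators, and $\Gamma^*[l]=G/N$.
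\end{thm}

\begin{proof}
The word metric of $\Lambda$ with respect to $\Ball_l$ is $\lceil|\cdot|/l\rceil$, and is hyperbolic uniformly in $l$. So there is a constant $C_0$ such that the trivial words of length at most $C_0$ in the alphabet $\Ball_l$ form a Dehn presentation of $\Lambda$. In it, the area of a trivial word is at most its length. Add the elements of $R_n$ as relators of length one, to get a presentation of $\Gamma_n$.

Let a word of length $q$, over the ultraproduct of these alphabets, represent $1\ne w\in N$. Take $g$ and $r$ from Lemma \ref{lem:area}. Every point of $[o,wo]$ is within distance $1$ of $w_1o$, for some prefix $w_1$ of the word. So $g=w_1g'$ with $\|g'\|\le2$, and $g'$ is a product of three letters. Inserting $g'r^{\pm1}g'^{-1}$ after $w_1$ costs one relator, adds seven letters, and decreases $f$. After at most $q/\kappa$ such steps the word is trivial in $G$. So the original word has area at most $Cq$ for almost every $n$, where $C=1+8/\kappa$.

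It follows that for each $M$ and almost every $n$, every trivial word of area at most $M$ has area at most $C$ times its length. Indeed, counterexamples would have bounded length and area, and so would define a word that represents an element of $N$. We now use the Gromov--Papasoglu local-to-global theorem (\cite{Pa}; see \cite[Appendix A]{Ol}). It states that if this holds for $M$ large enough in terms of $C$ and $C_0$, then all the trivial words satisfy a linear isoperimetric inequality, with a constant that depends only on $C$ and $C_0$.

So the $\Gamma_n$ are uniformly hyperbolic with respect to $\Ball_{l_n}$, and are $O(l_n)$-hyperbolic with respect to the original generators. Also, an element of $G$ that is trivial in $\Gamma^*$ is given by words of bounded length and bounded area, and so lies in $N$. Hence $\Gamma^*[l]=G/N$.

Suppose that the $\Gamma_n$ have non-trivial finite subgroups. These can be conjugated into balls of radius $O(l)$ \cite[III.$\Gamma$.3.2]{BH}. Let $Q\le G/N$ be their ultraproduct. For $g\in Q$ and an integer $j\geq1$, Theorem \ref{thm:lift} lifts $(g,g^j)$ to a pair $(t,t^j)$, whose norm is bounded independently of $j$. The translation length of $t$ in $Y$ is then $O(1/j)$. As $G$ is transitive on $Y$, the element $g$ is conjugate to images of elements of arbitrarily small norm.

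Choose such an element $t$ for some $g\ne1$, with $\|t\|<\kappa/2$. If $t$ is elliptic, conjugate it into $A$, and replace it by a power $(t_n^{m_n})$ that translates its axis by $\kappa/4$. In both cases we obtain a hyperbolic isometry $t$ of $Y$, with $\|t\|<\kappa/2$, whose image is conjugate into $Q$. This image is conjugate to the image of some $t'$ whose norm is smaller than the translation length of $t$. Since $\|(t,t')\|<\kappa$, Theorem \ref{thm:lift} shows that $t$ and $t'$ are conjugate in $G$, which is impossible. So the $\Gamma_n$ are torsion-free. They are non-elementary because $G/N$ is non-abelian, again by Theorem \ref{thm:lift}.

Finally, consider two conjugate pairs in $G/N$, whose entries have length at most $C'l$. By Theorem \ref{thm:lift} they lift to conjugate pairs in $G$, whose norms are bounded in terms of $C'$. By Corollary \ref{cor:linear} the lifts have a conjugator whose norm is bounded in terms of $C'$. Its image is the element $cu$ required in Definition \ref{def:conj}.
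\end{proof}

\section{Truth of Formulas over Random Quotients}\label{sec:final}

\begin{thm}\label{thm:det}
Let $\theta>\frac12$ and $0\le\rho<2\theta-1$, and let $\varphi(p)$ be a formula with constants from $\Lambda$. There is $M$ with the following property. Let $l\ge M$, let $R\subset\Ball_l$ be $(\theta,M)$-incompressible, and let $\pi:\Lambda\to\Gamma$ be the quotient by $R$. Then $\Lambda\models\varphi(p)\iff\Gamma\models\varphi(\pi(p))$ for every tuple with $\sum|p_i|\le\rho l$.
\end{thm}

\begin{proof}
Otherwise take a counterexample for each $M=n$, and apply Section \ref{sec:relators}. Include the constants of $\varphi$ in $p$. They have norm zero, so $\|p\|\le\rho<\kappa$. Then
\[
\Lambda^*\models\varphi(p)\iff G\models\varphi(p)\iff G/N\models\varphi(pN)\iff\Gamma^*\models\varphi(\pi(p)).
\]
The first equivalence is Theorem \ref{thm:short}(1) for $\Lambda$. The second is Theorem \ref{thm:lift}. The third is Theorem \ref{thm:short}(1) for the quotients, which applies by Theorem \ref{thm:quotients}. By \L o\'s's theorem, this contradicts the choice of the counterexamples.
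\end{proof}

\begin{proof}[Proof of the Main Theorem]
Choose $\theta$ with $\frac{1+\rho}2<\theta<1-d$, and take $M$ from Theorem \ref{thm:det}. We have $|\Ball_s|=e^{hs+o(s)}$ for some $h>0$. So, for $m\le M$, there are at most $|\Ball_l|^{\theta m+o(1)}$ tuples $y_1,\dots,y_M$ with $\sum|y_j|\le\theta ml$. Each of them gives boundedly many $m$-tuples of words of length at most $M$. There are at most $|\Ball_l|^{dm+o(1)}$ ways to choose $m$ of the random relators, and these equal a given $m$-tuple with probability at most $|\Ball_l|^{-m+o(1)}$. Hence the relators fail to be $(\theta,M)$-incompressible with probability at most
\[
\sum_{m=1}^M|\Ball_l|^{-(1-d-\theta)m+o(1)}=|\Ball_l|^{-(1-d-\theta)+o(1)}.
\]
Apply Theorem \ref{thm:det}, and let $\theta$ decrease to $\frac{1+\rho}2$.
\end{proof}

\begin{thm}\label{thm:sharp}
Consider Gromov's model of density $d<\frac12$ over $F_k=F(a_1,\dots,a_k)$, and let $\varphi(p)$ be the formula $\exists y\;p=y^2$.
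\begin{enumerate}
\item For $0<\rho<1-2d$, the conclusion of the Main Theorem fails with probability $|\Ball_l|^{-\frac{1-2d-\rho}2+o(1)}$. For $\rho=0$, the same is true of the sentence $\varphi(a_1)\vee\varphi(a_1a_2)$.
\item For $\rho>1-2d$, the conclusion fails with probability tending to one.
\end{enumerate}
\end{thm}

\begin{proof}
Let $0<\rho<1$. Consider the words $py^2$ of length $l$, where $p$ and $y$ are reduced, both begin and end with $a_1$, $\rho l-2<|p|\le\rho l$, and $p$ is not a square in $F_k$. These words are cyclically reduced, and there are $|\Ball_l|^{\frac{1+\rho}2+o(1)}$ of them. If one of them is a relator, then $\pi(p)$ is a square. Each of the $|\Ball_l|^{d+o(1)}$ independent relators has this form with probability $|\Ball_l|^{-\frac{1-\rho}2+o(1)}$. This gives the lower bound in (1), and gives (2) when $d>0$. For $\rho=0$, take $p=a_1$ or $p=a_1a_2$ according to the parity of $l$. For $d=0$ and $\rho>1$, take $p$ to be a relator. The upper bound in (1) is the Main Theorem.
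\end{proof}

\begin{rem}\label{rem:tarski}
Theorem \ref{thm:det} contains the answer to Tarski's question given in \cite{Se6,KM}. Let $\Lambda=F_{k+1}$ with $k\ge2$, and choose $\theta>\frac12$ with $(2k+1)^\theta<2k-1$. There are $(2k-1)^{l+o(l)}$ elements $r=a_{k+1}w$ of length $l$ with $w\in F_k$. By the count above, for every $M$ and all large $l$, one of the sets $\{r\}$ is $(\theta,M)$-incompressible. The quotient by $r$ is a retraction onto $F_k$. So a sentence with constants from $F_k$ is true over $F_{k+1}$ if and only if it is true over $F_k$.
\end{rem}

\end{document}
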